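\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{innerass}{Assumption}
\newenvironment{assumption}[1]{\renewcommand\theinnerass{#1}\innerass}{\endinnerass}
\def\E{\mathbb E}\def\PP{\mathbb P}\def\R{\mathbb R}\def\T{\mathbb T}
\def\cP{\mathcal P}\def\cH{\mathcal H}\def\cF{\mathcal F}\def\cB{\mathcal B}
\def\cV{\mathcal V}\def\cE{\mathcal E}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cR{\mathcal R}\def\cK{\mathcal K}\def\cW{\mathcal W}
\def\sH{\mathsf H}\def\sF{\mathsf F}\def\wU{\widehat U}
\def\bx{\bm x}\def\dv{\operatorname{div}}\def\one{\mathbf 1}

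\title[A non-central limit theorem for mean field games]{Mean field games at the first singularity of the master equation: A non-central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The central limit theorem for mean field games rests on a smooth solution of the master equation. Without monotonicity, this solution may exist only up to a critical horizon, where the equilibrium degenerates. We determine the fluctuations of the closed-loop Nash equilibria of the $n$-player game at this horizon. The players control diffusions on a torus of any dimension, and the game need not be separable or potential. At the simplest singularity, and for well-prepared initial states, the empirical measure deviates from its limit by $n^{-1/4}$, along the kernel of the linearized mean field game system. The amplitude has a limiting density proportional to $\exp(-c\xi^4)$. We obtain the limit law throughout the critical window, for degeneracies of any finite order and, under a gradient condition, for kernels of any dimension. For independent initial states the simplest singularity gives fluctuations of order $n^{-1/6}$, and the limit is the cube root of a Gaussian variable. The proof reduces the Nash system to a finite-dimensional martingale problem, which is solved by stochastic localization.
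\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\textit{Fluctuations and the master equation.}
Delarue, Lacker and Ramanan \cite{DLR} proved that the empirical measure $m^n$ of a closed-loop Nash equilibrium has Gaussian fluctuations of size $n^{-1/2}$ around the mean field equilibrium. Following \cite{CDLL}, they assume that the master equation has a smooth solution $U$ on the whole time interval, and they use $U$ to replace the game by a McKean--Vlasov particle system. The same hypothesis underlies the finite-state results \cite{BC,CP} and the sharp propagation of chaos in \cite{AL}. It holds for short horizons and under monotonicity conditions. Games that reward imitation, however, can undergo a phase transition. At a critical horizon the derivative of $U$ in the measure blows up, and beyond it several equilibria coexist.

Phase transitions have been studied at the mean field level, for instance in the Kuramoto game \cite{CCS} and in an Ising game \cite{HKK}. For $n$-player games without a smooth $U$, the literature concerns mainly the law of large numbers. Limit points are weak equilibria \cite{Lacker}. The selected equilibrium is known for a two-state closed-loop model \cite{CDFP}, and for open-loop equilibria of some linear-quadratic and submodular games \cite{DFT,CDi,DJS}. To our knowledge, no fluctuation theorem is available for a stochastic differential game at the transition itself. This paper proves one.
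\vspace{4pt}

\textit{Main results.}
Let $\bar m$ be a mean field equilibrium on $[0,T]$ that is nondegenerate on $[t,T]$ for each $t>0$, but not on $[0,T]$. Suppose first that the linearized system has a one-dimensional kernel, with measure component $\rho$. A Lyapunov--Schmidt reduction describes the nearby equilibria as the zeros of a scalar function $\Psi(\lambda)$, where $\lambda$ is the amplitude along $\rho$. In the simplest case $\Psi(\lambda)=c\lambda^3+O(\lambda^4)$. If the initial states are deterministic and approximate $\bar m_0$ well enough, we prove that
\begin{equation}\label{eq:intro}
n^{1/4}\,(m^n_t-\bar m_t)_{t\in[0,T]}\ \Longrightarrow\ (\Xi\rho_t)_{t\in[0,T]},
\qquad \PP(\Xi\in d\xi)\propto\exp\Bigl(-\frac{A_0}{\Sigma_0}\,\frac{c\,\xi^4}{4}\Bigr)d\xi .
\end{equation}
The constants $A_0$ and $\Sigma_0$ are explicit integrals against $\bar m_0$. The first measures how strongly the players react to an anticipated amplitude. The second measures the noise in the critical direction. More generally, we show the following.
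\begin{enumerate}
\item If $\Psi$ vanishes to order $q$, the fluctuations have size $n^{-1/(q+1)}$. Throughout the critical window, including horizons slightly past the critical one, the limit is a Gibbs law whose potential is a primitive of the rescaled $\Psi$ (Theorem \ref{th:main}).
\item For independent initial states, as in \cite{DLR}, the size is $n^{-1/(2q)}$ and the limit is the $q$-th root of a Gaussian variable (Theorem \ref{th:iid}).
\end{enumerate}
Both theorems extend to kernels of higher dimension, the first under a gradient condition.

The law in \eqref{eq:intro} is the one found by Ellis and Newman \cite{EN} for the critical Curie--Weiss model. See \cite{Dawson,BAB} for interacting diffusions, and \cite{AP} for a random field analogue of (2). Those results concern a given Gibbs measure or a given dynamics. Here the drift is defined implicitly by the Nash system, it anticipates the future, and there may be no potential. That a Gibbs law nevertheless appears is part of the conclusion.
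\vspace{4pt}

\textit{Strategy of proof.}
The stability estimate of \cite{CDLL,DLR} has a constant that is exponential in $\int\|D_\mu U\|^2dt$. In our setting $\|D_\mu U\|$ grows like $1/t$, so that estimate cannot be used near time zero. We work along the equilibrium trajectory instead, in three steps.

First, we introduce an outside player, who observes the game and does not affect it. The true players follow his feedback up to an error controlled by $1/n$ times the variance of his future value. This is a quantitative form of an averaging idea of Lacker \cite{Lacker}.

Second, freezing $\lambda$ gives a family $\wU(t,\mu,\lambda)$ of local solutions of the master equation that stay smooth through the singularity. Let $\Lambda$ be the amplitude that is eventually realized, and let $Y_t=\E[\Lambda\,|\,\cF_t]$. We show that the outside player's value is close to $\wU(t,m^n_t,Y_t)$, and that
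\begin{equation}\label{eq:intro2}
\E\Bigl[\Psi(\Lambda)+A_0\int_0^t(\Lambda-Y_s)\,ds+N_t\,\Big|\,\cF_t\Bigr]\approx0,
\end{equation}
where $N$ is a martingale with bracket close to $\Sigma_0t/n$. The errors are governed by $\int\E|\Lambda-Y_t|^2dt$. An energy identity bounds this quantity by $C\log n/n$.

Third, we show that \eqref{eq:intro2} determines the law of $\Lambda$. The exact solution of \eqref{eq:intro2} is the process of stochastic localization \cite{Eldan}, in the filtering form of \cite{EM}. Its drift is a Cole--Hopf solution of the viscous Burgers equation. For $q=3$ this is the profile that describes shock formation in \cite{Ilin}.
\vspace{4pt}

\textit{Assumptions and examples.}
We work on the torus, with smooth data and without common noise. The fluctuation theorems take as an input that $m^n$ concentrates around $\bar m$. Theorem \ref{th:LLN} proves this when the singularity is the first one that the population can reach. All hypotheses are verified in Section \ref{se:example} for a non-potential game and for a Kuramoto-type game. We do not treat horizons that exceed the critical one by a fixed amount.
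\vspace{4pt}

\textit{Organization of the paper.}
Section \ref{se:model} introduces the games, the reduction and the assumptions, and Section \ref{se:results} states the results. Section \ref{se:estimates} contains the main estimates and the law of large numbers. The limit theorems are proved in Section \ref{se:proofs}, and Section \ref{se:example} gives the examples. Appendix \ref{ap:reduction} contains the deterministic arguments.

\section{Nash systems and critical equilibria}\label{se:model}

\subsection{Notation and data}
Let $\T=(\R/2\pi\mathbb Z)^d$, and let $\cP$ be the set of probability measures on $\T$. We write $\cH^s$ for the Sobolev space of order $s$ on $\T$, and $\|\cdot\|_s$ for its norm. Fix an integer $r>d/2+3$. Measures are regarded as elements of $\cH^{-r}$, and value functions as elements of $\cH^{r+1}$. The set $\cP$ is compact in $\cH^{-r+3}$, and $x\mapsto\delta_x$ is of class $C^3$ from $\T$ to $\cH^{-r}$. We often use the bound $\|e^{t\Delta}f\|_{s+1}\le Ct^{-1/2}\|f\|_s$ on bounded time intervals, together with Gronwall's lemma for the kernel $t^{-1/2}$.

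The data are a horizon $T>0$, a Hamiltonian $H(x,p,m)$ and a terminal cost $g(x,m)$. We set
\[
\sH(m,u)=H(\cdot,Du,m),\qquad \sF(m,u)=\dv\bigl(m\,D_pH(\cdot,Du,m)\bigr).
\]

\subsection{The $n$-player game}
The game is played on $[t_n,T]$, where $t_n\ge-1$. Player $i$ controls $dX^i_t=\alpha^i_tdt+\sqrt2\,dB^i_t$, where the $B^i$ are independent Brownian motions. He pays the running cost $\sup_p[-\alpha^i_t\cdot p-H(X^i_t,p,m^n_t)]$ and the terminal cost $g(X^i_T,m^n_T)$. Here $m^n_t=m^n_{\bm X_t}$ and $m^n_{\bx}=n^{-1}\sum_j\delta_{x_j}$. The Nash system is
\begin{equation}\label{eq:nash}
\partial_tv^i+\sum_j\Delta_{x_j}v^i+\sum_{j\ne i}\alpha^j\cdot D_{x_j}v^i=H(x_i,D_{x_i}v^i,m^n_{\bx}),\qquad v^i(T,\bx)=g(x_i,m^n_{\bx}),
\end{equation}
where $\alpha^j(t,\bx)=-D_pH(x_j,D_{x_j}v^j,m^n_{\bx})$. The feedbacks $\alpha^j$ form a closed-loop Nash equilibrium, and $\bm X$ denotes its state process. We write $\E_t$ for conditional expectation given the $\sigma$-field $\cF_t$ generated by the initial states and by the noises up to time $t$.

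\begin{assumption}{\textbf A}\label{as:A}$ $
\begin{enumerate}
\item For all $j$ and $R$, the maps $m\mapsto H(\cdot,\cdot,m)\in C^j(\T\times\{|p|\le R\})$ and $m\mapsto g(\cdot,m)\in C^j(\T)$ are infinitely differentiable on $\cH^{-r}$. Each derivative is bounded on bounded sets.
\item For $m\in\cP$, we have $0\le D^2_pH\le C_0I$ and $|D_xH|\le C_1(1+|p|)$.
\item For each $n$, system \eqref{eq:nash} has a classical solution on $[-1,T]$.
\end{enumerate}
\end{assumption}

Part (1) covers smooth functions of smooth convolutions or moments of $m$. Part (3) is also assumed in \cite{DLR}. It follows from \cite{LSU} when $D_pH$ is bounded; see \cite[Section 6.3.1]{CD2} for quadratic Hamiltonians. With suprema over $x\in\T$ and $m\in\cP$, put
\[
L=(1+\sup|D_xg|)e^{C_1(T+1)}-1,\qquad M_0=\sup_{|p|\le L}|D_pH(x,p,m)|.
\]

\subsection{The mean field game and the master equation}
An equilibrium from $(t,\mu)$ is a mild solution, in $C([t,T];\cH^{-r}\times\cH^{r+1})$, of
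\begin{equation}\label{eq:mfg}
\partial_sm=\Delta m+\sF(m,u),\quad -\partial_su=\Delta u-\sH(m,u),\quad m_t=\mu,\quad u_T=g(\cdot,m_T).
\end{equation}
If $\mu\in\cP$, then $m$ stays in $\cP$, $|Du|\le L$, and $u$ is bounded in every $\cH^j$, as in Lemma \ref{le:w} below. The \emph{kernel} of an equilibrium is the space of solutions $(\rho,z)$ of the linearization of \eqref{eq:mfg} with $\rho_t=0$. It has finite dimension. An equilibrium with trivial kernel is called \emph{nondegenerate}; this is the notion of stability of \cite{BrC}. The master equation for $U(t,\mu)\in\cH^{r+1}$ reads
\begin{equation}\label{eq:master}
\partial_tU+D_\mu U\bigl[\Delta\mu+\sF(\mu,U)\bigr]=-\Delta U+\sH(\mu,U),\qquad\mu\in\cP,
\end{equation}
where $D_\mu$ is the Fr\'echet derivative in $\cH^{-r}$.

\subsection{Reduction near a degenerate equilibrium}
Fix an equilibrium $(\bar m,\bar u)$ from $(0,\bar m_0)$, with $\bar m_0\in\cP$ and with a kernel of dimension $k\ge1$. Set $\bar m_t=\bar m_0$ for $t<0$. For $\lambda\in\R^k$, consider the following system for $(m,u)$ and $\psi\in\R^k$:
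\begin{equation}\label{eq:bordered}
\begin{aligned}
&\partial_sm=\Delta m+\sF(m,u), &&m_t=\mu,\qquad \ell(m-\bar m)=\lambda,\\
&{-\partial_su}=\Delta u-\sH(m,u)+\psi\cdot\omega_s,\quad &&u_T=g(\cdot,m_T)+\psi\cdot\omega_* .
\end{aligned}
\end{equation}
The functions $\omega_s(x)$ and $\omega_*(x)$ are smooth and $\R^k$-valued, and $\omega_s$ vanishes for $s$ below some positive time. The map $\ell$ is an $\R^k$-valued finite linear combination of evaluations $\langle m_s,\varphi\rangle$, with $s>0$ and $\varphi$ smooth. Thus $\psi$ is the size of the tax needed to sustain an equilibrium with amplitude $\lambda$. We call $(\omega,\omega_*,\ell)$ \emph{admissible} if, for $t=0$, the homogeneous linearization of \eqref{eq:bordered} at $(\bar m,\bar u,0)$ has only the zero solution.

\begin{proposition}\label{pr:reduction}
Under Assumption \ref{as:A}, admissible triples exist. Given one, there is $\eta_0>0$ such that \eqref{eq:bordered} has a unique solution near $(\bar m,\bar u,0)$ whenever $|t|,\|\mu-\bar m_0\|_{-r},|\lambda|\le\eta_0$. Write
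\[
m^{t,\mu,\lambda}=m,\qquad \wU(t,\mu,\lambda)=u_t,\qquad \Psi(t,\mu,\lambda)=\psi .
\]
\begin{enumerate}[(i)]
\item These maps are smooth in $(\mu,\lambda)$. Each derivative is bounded, and is continuous in $t$ when evaluated on fixed directions.
\item As long as $(s,m_s,\lambda)$ stays in this domain, the solution from $(s,m_s,\lambda)$ is the restriction of the solution from $(t,\mu,\lambda)$. For $\mu\in\cP$, the map $\wU(\cdot,\cdot,\lambda)$ solves \eqref{eq:master}, and
\begin{equation}\label{eq:transport}
\partial_t\Psi+D_\mu\Psi\bigl[\Delta\mu+\sF(\mu,\wU)\bigr]=0 .
\end{equation}
\item At $(0,\bar m_0,0)$, we have $\Psi=0$ and $\partial_\lambda\Psi=0$, and the $\lambda$-derivatives of $(m,u)$ form a basis of the kernel. We write $\rho=(\rho^1,\dots,\rho^k)$ for their measure components.
\item Define $\zeta\in(\cH^r)^k$ by $D_\mu\Psi[\nu]=\langle\nu,\zeta\rangle$. For $\mu\in\cP$, define the $k\times k$ matrices
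\[
A_{ab}=\int D_x\zeta_a\cdot D^2_pH(x,D_x\wU,\mu)\,D_x\partial_{\lambda_b}\wU\,d\mu,\qquad
\Sigma_{ab}=2\int D_x\zeta_a\cdot D_x\zeta_b\,d\mu .
\]
Let $\zeta_0,A_0,\Sigma_0$ be the values of $\zeta,A,\Sigma$ at $(0,\bar m_0,0)$. Then
\[
|A-A_0|+|\Sigma-\Sigma_0|\le C\bigl(|t|+\|\mu-\bar m_0\|_{-r}+|\lambda|\bigr)^{1/4}.
\]
\end{enumerate}
\end{proposition}

The proof is in Appendix \ref{ap:reduction}. The zeros of $\Psi(t,\mu,\cdot)$ correspond to the equilibria from $(t,\mu)$ near $\bar m$. An integration by parts shows that
\begin{equation}\label{eq:A}
A=-D_\mu\Psi\bigl[\partial_\lambda\sF(\mu,\wU)\bigr].
\end{equation}
Differentiating $\Psi(t,\bar m_t,\lambda)$ in time, and using \eqref{eq:transport} and \eqref{eq:A}, we obtain
\begin{equation}\label{eq:unfold}
\Psi(t,\bar m_t,\lambda)=\Psi(0,\bar m_0,\lambda)+t\,(A_0+o(1))\,\lambda\qquad\text{as }t\downarrow0,\ \lambda\to0 .
\end{equation}

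\subsection{Assumptions}
We fix one admissible triple. If $A_0$ is invertible, then so is $\Sigma_0$. In that case we replace $\Psi$ by $A_0^\top\Sigma_0^{-1}\Psi$, which amounts to a linear change of $(\omega,\omega_*)$. After this \emph{normalization}, $A_0=\Sigma_0$ is symmetric and positive definite. The normalization is in force from now on.

\begin{assumption}{\textbf B}\label{as:B}$ $
\begin{enumerate}
\item For each $t\in(0,T]$, the restriction of $(\bar m,\bar u)$ to $[t,T]$ is nondegenerate.
\item The matrix $A_0$ is invertible.
\item $\Psi(0,\bar m_0,\lambda)=P_0(\lambda)+O(|\lambda|^{q+1})$, where $P_0$ is a homogeneous polynomial map of degree $q\ge3$, and $h\cdot DP_0(\lambda)h>0$ for all nonzero $h,\lambda\in\R^k$.\end{enumerate}
\end{assumption}

By (1), the master equation has a smooth local solution $U$ along $\bar m$ for $t>0$. By (2) and \eqref{eq:unfold}, $D_\mu U(t,\bar m_t)$ blows up like $1/t$. For $k=1$, part (3) says that $P_0(\lambda)=c\lambda^q$ with $q$ odd and $c>0$.

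We consider two kinds of initial conditions. Either the initial states are deterministic, with $t_n\to0$ and $m^n_{t_n}\to\bar m_0$, or $t_n=0$ and they are i.i.d.\ with law $\bar m_0$, independent of the noises. A negative $t_n$ means that the horizon exceeds the critical one. We set $m^n_t=m^n_{t_n}$ for $t<t_n$, and
\[
\iota_n=|t_n|+\|m^n_{t_n}-\bar m_0\|_{-r}.
\]

\begin{assumption}{\textbf C}\label{as:C}
For every $\eta>0$, $\PP\bigl(\sup_{t_n\le t\le T}\|m^n_t-\bar m_t\|_{-r}>\eta\bigr)=O(1/n)$.
\end{assumption}

The next condition involves only the mean field game. Let $\cR$ be the set of pairs $(t,m_t)$, where $t\in[0,T]$ and $m$ is a $\cP$-valued solution of $\partial_tm=\Delta m-\dv(m\alpha)$ started from $\bar m_0$, with $|\alpha|\le M_0$. This reachable set is compact, because the bound on the flux passes to weak limits.

\begin{assumption}{\textbf{C'}}\label{as:C'}
There is exactly one equilibrium from each $(t,\mu)\in\cR$, and it is nondegenerate if $t>0$.
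\end{assumption}

\section{Statements of main results}\label{se:results}

\subsection{Law of large numbers}

\begin{theorem}\label{th:LLN}
Assumptions \ref{as:A} and \ref{as:C'} imply Assumptions \ref{as:B}(1) and \ref{as:C}. If, in addition, $k=1$, $A_0\ne0$, and $\Psi(0,\bar m_0,\cdot)$ does not vanish to infinite order at $0$, then they also imply \ref{as:B}(3).
\end{theorem}

\subsection{Critical fluctuations}
Put $\kappa_n=n^{-1/(q+1)}$. Let $P_n$ be the Taylor polynomial of degree $q$, at the origin, of
\[
\xi\longmapsto\kappa_n^{-q}\,\Psi(t_n,m^n_{t_n},\kappa_n\xi).
\]
Its part of degree $q$ converges to $P_0$. The \emph{critical window} is the range of initial data for which its other coefficients stay bounded.

\begin{theorem}\label{th:main}
Let Assumptions \ref{as:A}, \ref{as:B} and \ref{as:C} hold, with deterministic initial states such that $\iota_n=o(\kappa_n)$. Suppose that there are real polynomials $\Phi_n\to\Phi$ of degree $q+1$ such that the coefficients of $P_n-\nabla\Phi_n$ are $O(n^{-\beta})$ for some $\beta>0$. Then, in law on $C([0,T];\cH^{-r})$,
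\[
n^{1/(q+1)}(m^n-\bar m)\ \Longrightarrow\ \Xi\cdot\rho,\qquad \PP(\Xi\in d\xi)\propto e^{-\Phi(\xi)}d\xi .
\]
\end{theorem}

When $k=1$, every polynomial is a gradient, and the hypothesis only says that $P_n$ converges. For $q=3$, the limit laws then have densities proportional to $\exp(-c\xi^4/4-c_2\xi^3-c_1\xi^2-c_0\xi)$. These can be bimodal, so the theorem describes the onset of the coexistence of equilibria. Theorems \ref{th:LLN} and \ref{th:main} give the following statement at the critical point itself.

\begin{corollary}\label{co:scalar}
Let Assumptions \ref{as:A} and \ref{as:C'} hold, with $k=1$ and $A_0\neq0$. Suppose that $\Psi(0,\bar m_0,\lambda)=c\lambda^q+O(\lambda^{q+1})$ with $c\ne0$. Then $q$ is odd and $c>0$. If $t_n=0$ and the initial states are deterministic, with $\|m^n_0-\bar m_0\|_{-r}=o(n^{-q/(q+1)})$, then
\[
n^{1/(q+1)}(m^n-\bar m)\ \Longrightarrow\ \Xi\rho,\qquad\PP(\Xi\in d\xi)\propto\exp\bigl(-c\,\xi^{q+1}/(q+1)\bigr)d\xi .
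\]
\end{corollary}

Undoing the normalization gives \eqref{eq:intro}. Independent initial states usually fall outside the critical window, and then their sampling error dominates. Note that $P_0$ is a homeomorphism of $\R^k$, since it is strictly monotone and coercive.

\begin{theorem}\label{th:iid}
Let Assumptions \ref{as:A}, \ref{as:B} and \ref{as:C} hold, with i.i.d.\ initial states. Then, in law on $C([0,T];\cH^{-r})$,
\[
n^{1/(2q)}(m^n-\bar m)\ \Longrightarrow\ P_0^{-1}(G)\cdot\rho,
\]
where $G$ is a centered Gaussian vector whose covariance is that of $\zeta_0$ under $\bar m_0$.
\end{theorem}

\begin{remark}
The proof of Theorem \ref{th:main} gives an algebraic rate for the amplitude; see \eqref{eq:rate}. It also shows that the amplitude is decided in an initial layer whose length is $n^{-(q-1)/(q+1)}$, up to a logarithm. Theorem \ref{th:iid} needs no gradient condition. For deterministic initial states and $k\ge2$, we do not identify the limit when that condition fails.
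\end{remark}

\section{Main estimates}\label{se:estimates}

We write $m_t$ for $m^n_t$ and take $n$ large. Constants $C$ do not depend on $n$.

\subsection{An outside player}
Let $\cL=\partial_t+\sum_j(\Delta_{x_j}+\alpha^j\cdot D_{x_j})$, and consider the equation
\begin{equation}\label{eq:w}
\cL w+\Delta_xw=H(x,D_xw,m^n_{\bx}),\qquad w(T,x,\bx)=g(x,m^n_{\bx}).
\end{equation}
Its solution $w(t,x,\bx)$ is the value function of an extra player at $x$, who observes the others but is not counted in the empirical measure.

\begin{lemma}\label{le:w}
Equation \eqref{eq:w} has a solution that is of class $C^{1,2}$, together with all its $x$-derivatives. Moreover $|D_xw|\le L$, and $\|w(t,\cdot,\bx)\|_j\le C_j$ for every $j$.
\end{lemma}

\begin{proof}
In $H$, replace $p$ by a smooth bounded truncation that does not increase $|p|$ and equals $p$ for $|p|\le L$. The equation is then semilinear and uniformly parabolic, with H\"older coefficients, so it has a classical solution \cite{LSU}. The coefficients of $\cL$ do not depend on $x$, so the equation can be differentiated in $x$ any number of times. The maximum principle bounds $w$. Applied to directional derivatives in $x$, it gives
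\[
\sup|D_xw(t)|\le\sup|D_xg|+C_1\int_t^T\bigl(1+\sup|D_xw(s)|\bigr)ds .
\]
Hence $|D_xw|\le L$, and the truncation is inactive. Moser's inequality now gives $\|\sH(m,w)\|_j\le C_j(1+\|w\|_{j+1})$. If $\bm X$ starts from $\bx$ at time $t$, then
\[
w(t,\cdot,\bx)=\E\Bigl[e^{(T-t)\Delta}g(\cdot,m_T)-\int_t^Te^{(s-t)\Delta}\sH\bigl(m_s,w(s,\cdot,\bm X_s)\bigr)ds\Bigr].
\]
Apply Gronwall's lemma to $\sup_{\bx}\|w(t,\cdot,\bx)\|_{j+1}$.
\end{proof}

Define
\[
u_t=w(t,\cdot,\bm X_t),\qquad Z^j_t=D_{x_j}w(t,\cdot,\bm X_t),\qquad Q_t=\sum_j\|Z^j_t\|_{r+1}^2 .
\]
The deviations of the true players from the outside player's feedback are
\[
e^i_t=\alpha^i(t,\bm X_t)+D_pH\bigl(X^i_t,Du_t(X^i_t),m_t\bigr),\qquad e_t=\Bigl(\frac1n\sum_i|e^i_t|^2\Bigr)^{1/2}.
\]
It\^o's formula gives
\begin{equation}\label{eq:system}
\begin{aligned}
du_t&=\bigl(-\Delta u_t+\sH(m_t,u_t)\bigr)dt+\sqrt2\,\textstyle\sum_jZ^j_t\cdot dB^j_t,\\
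dm_t&=\bigl(\Delta m_t+\sF(m_t,u_t)+\mathsf e_t\bigr)dt+dM_t .
\end{aligned}
\end{equation}
Here $\mathsf e_t=-n^{-1}\sum_i\dv(e^i_t\delta_{X^i_t})$, so that $\|\mathsf e_t\|_{-r}\le Ce_t$. The martingale $M$ starts from $0$ and satisfies $dM_t=-\sqrt2\,n^{-1}\sum_i\dv(\delta_{X^i_t}dB^i_t)$. Its bracket in $\cH^{-r+2}$ has density at most $C/n$. For $m\in\cP$, the map $u\mapsto\sF(m,u)$ is smooth from $\cH^{r+1}$ to $\cH^{-r}$, with bounds independent of $m$.

We need one linear estimate. Let $R$ be a bounded adapted process in $\cH^{r+1}$ with $dR=(-\Delta R+f)dt+dN$, where $N$ is a square-integrable continuous martingale in $\cH^{r+1}$. Then, for $s\le t$,
\begin{equation}\label{eq:energy}
\E\|R_s\|_{r+1}^2+\E\|N_t-N_s\|_{r+1}^2\le\E\|R_t\|_{r+1}^2+\E\int_s^t\bigl(\|R\|_{r+1}^2+\|f\|_r^2\bigr).
\end{equation}
To see this, apply It\^o's formula to the squared modulus of the $j$-th Fourier coefficient, use $2|ab|\le(1+|j|^2)|a|^2+(1+|j|^2)^{-1}|b|^2$, and sum over $j$. Taking $R=u$ gives $\E\int_{t_n}^TQ_tdt\le C$.

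\begin{lemma}\label{le:price}
For every $s\in[t_n,T]$,
\[
\E\int_s^Te_t^2\,dt\le\frac Cn\,\E\int_s^TQ_t\,dt\le\frac Cn .
\]
\end{lemma}

\begin{proof}
Fix $i$, and set $y(t,\bx)=v^i(t,\bx)-w(t,x_i,\bx)$. This function vanishes at time $T$. It is bounded uniformly in $n$, by the maximum principle applied to \eqref{eq:nash} and \eqref{eq:w}. Put $p=D_{x_i}v^i$, $p'=D_xw(t,x_i,\bx)$ and $Z=D_{x_i}w(t,\cdot,\bx)$. Subtracting the two equations gives
\[
\cL y=H(p)-H(p')-D_pH(p)\cdot(p-p')-2\dv_xZ(x_i),\qquad D_{x_i}y=p-p'-Z(x_i),
\]
where the omitted arguments of $H$ are $(x_i,m^n_{\bx})$. By \ref{as:A}(2),
\[
|\cL y|\le C\bigl(|D_{x_i}y|^2+\|Z\|_{r+1}+\|Z\|_{r+1}^2\bigr).
\]
Let $\phi(y)=\cosh(ay)-1$, with $a$ so large that $\phi''\ge C|\phi'|+1$. On the range of $y$, the function $\phi'$ is bounded and $|\phi'|^2\le C\phi$. Therefore
\[
\cL\phi(y)\ge|D_{x_i}y|^2-C\phi(y)-C\|Z\|_{r+1}^2 .
\]
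It\^o's formula and Gronwall's lemma give $\E\int_s^T|D_{x_i}y|^2dt\le C\,\E\int_s^T\|Z^i_t\|_{r+1}^2dt$. Since $|e^i|\le C|p-p'|$, the same bound holds for $\E\int_s^T|e^i_t|^2dt$. Now average over $i$.
\end{proof}

In particular, the random variable $\cN=\int_{t_n}^Te_tdt+\sup_t\|M_t\|_{-r+2}$ satisfies $\E\cN^2\le C/n$.

\subsection{Comparison with a solution of the master equation}
A \emph{field} is a map $V(t,\mu)\in\cH^{r+1}$ with the following properties. It is bounded, together with its first two derivatives in $\mu\in\cH^{-r}$. The map $(t,\bx)\mapsto V(t,m^n_{\bx})$ is $C^{1,2}$ with values in $\cH^{r-1}$. Finally, $V$ satisfies \eqref{eq:master} up to a remainder bounded in $\cH^r$. The field is \emph{exact} where this remainder vanishes. The next lemma is proved in Appendix \ref{ap:reduction}.

\begin{lemma}\label{le:U}
Let $\delta>0$. Let $\mathcal S=\{(t,\bar m_t):t\ge\delta\}$ under Assumption \ref{as:B}(1), or $\mathcal S=\cR\cap\{t\ge\delta\}$ under Assumption \ref{as:C'}. There is a field $U$ that is exact on a neighborhood of $\mathcal S$ in $[\delta,T]\times\cP$. On this neighborhood, $U(t,\mu)$ is the value $u_t$ of an equilibrium from $(t,\mu)$. In the first case this is the only equilibrium near $(\bar m,\bar u)$, and in the second case it is the only equilibrium.
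\end{lemma}

Let $V$ be a field that is exact along $(t,m_t)$ outside an event $\cB$. By \eqref{eq:system} and It\^o's formula, $R_t=u_t-V(t,m_t)$ satisfies
\begin{equation}\label{eq:R}
dR_t=(-\Delta R_t+\Gamma_t+\mathsf r_t)\,dt+\sqrt2\,\textstyle\sum_jZ^j_t\cdot dB^j_t-D_\mu V[dM_t],
\end{equation}
where
\[
\Gamma_t=\sH(m_t,u_t)-\sH(m_t,V)-D_\mu V\bigl[\sF(m_t,u_t)-\sF(m_t,V)\bigr].
\]
The term $\mathsf r_t$ collects the It\^o correction, the term $D_\mu V[\mathsf e_t]$ and the remainder of the field. Thus
\begin{equation}\label{eq:Gamma}
\|\Gamma_t\|_r\le C\|R_t\|_{r+1},\qquad\|\mathsf r_t\|_r\le C(1/n+e_t+\one_\cB).
\end{equation}

\begin{lemma}\label{le:compare}
Let $t_n\le s\le t\le T$, and let $V$ and $R$ be as above on $[s,t]$.
\begin{enumerate}[(i)]
\item $\E\|R_s\|_{r+1}^2+\E\int_s^tQ\le C\bigl(\E\|R_t\|_{r+1}^2+1/n+\PP(\cB)\bigr)$. Here $V$ may depend on an $\cF_s$-measurable parameter.
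\item If $m'$ is a $\cP$-valued solution of $\partial_tm'=\Delta m'+\sF(m',V(\cdot,m'))$ on $[s,t]$, then
\[
\sup_{[s,t]}\|m-m'\|_{-r}\le C\Bigl(\|m_s-m'_s\|_{-r}+\int_s^t\|R\|_{r+1}+\cN\Bigr).
\]
This holds pathwise, so $V$ may depend on any random parameter.
\end{enumerate}
In both parts, the bounds on $V$ are assumed to be uniform in the parameter.
\end{lemma}

\begin{proof}
For (i), apply \eqref{eq:energy} to \eqref{eq:R}. Then use \eqref{eq:Gamma}, Lemma \ref{le:price}, the bound on the bracket of $M$, and Gronwall's lemma.

For (ii), write both equations in mild form. The map $\mu\mapsto\sF(\mu,V(\cdot,\mu))$ is Lipschitz from $(\cP,\|\cdot\|_{-r})$ to $\cH^{-r-1}$, and $\|\sF(m,u)-\sF(m,V(\cdot,m))\|_{-r}\le C\|R\|_{r+1}$. An integration by parts in time bounds the stochastic convolution of $M$ in $\cH^{-r}$ by $C\sup\|M\|_{-r+2}$. Gronwall's lemma completes the proof.
\end{proof}

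\begin{proof}[Proof of Theorem \ref{th:LLN}]
Since $(t,\bar m_t)\in\cR$, Assumption \ref{as:B}(1) holds.

Let $\tilde m$ solve the linear Fokker--Planck equation from $(0,\bar m_0)$ with the random drift $-D_pH(\cdot,Du_t,m_t)$, set to zero before $t_n$. Then $(t,\tilde m_t)\in\cR$. The proof of Lemma \ref{le:compare}(ii) gives $\sup_{[0,T]}\|m-\tilde m\|_{-r}\le C(\iota_n+\cN)$. Moreover, $\PP(\iota_n+\cN>a)=O(1/n)$ for each $a>0$.

Fix $\eta>0$. Equilibria with initial measure in $\cP$ form a relatively compact family, and the one from $(0,\bar m_0)$ is unique. Also $\|\tilde m_t-\bar m_0\|_{-r}\le Ct$. We can therefore choose a deterministic $\delta>0$ with two properties: $\tilde m$ is within $\eta/2$ of $\bar m$ on $[0,\delta]$, and the equilibrium $m'$ from $(\delta,\tilde m_\delta)$ is within $\eta/2$ of $\bar m$ on $[\delta,T]$.

Take $U$ from the second case of Lemma \ref{le:U}. It is exact along $(t,m_t)_{t\ge\delta}$ outside an event of probability $O(1/n)$. By Lemma \ref{le:compare}(i), $\E\|u_t-U(t,m_t)\|_{r+1}^2\le C/n$ for $t\ge\delta$. The path $m'$ stays in $\cR$, so Lemma \ref{le:compare}(ii) applies to it. Chebyshev's inequality gives Assumption \ref{as:C}; on $[t_n,0]$ we simply use $\|m_t-\bar m_0\|_{-r}\le C(\iota_n+\cN)$.

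Finally, let $k=1$ and $\Psi(0,\bar m_0,\lambda)=c\lambda^q+O(\lambda^{q+1})$, with $c\ne0$ and $q\ge2$. By \eqref{eq:unfold},
\[
\Psi(t,\bar m_t,\lambda)/\lambda=c\lambda^{q-1}(1+o(1))+t(A_0+o(1)),\qquad A_0>0 .
\]
If $q$ were even or $c<0$, this would vanish at some small $\lambda\ne0$ for small $t>0$. There would then be two equilibria from $(t,\bar m_t)$, contrary to \ref{as:C'}.
\end{proof}

\subsection{The amplitude}
From now on, Assumptions \ref{as:A}, \ref{as:B} and \ref{as:C} hold. A linear change of $\lambda$, with the transposed change of $\Psi$, preserves the hypotheses and conclusions of Theorems \ref{th:main} and \ref{th:iid}. We may thus assume that $A_0=\Sigma_0=I$.

Multiply $\wU$ and $\Psi$ by a smooth cutoff in $\mu$ that equals $1$ for $\|\mu-\bar m_0\|_{-r}\le\eta_0/2$ and is supported in their domain. We keep the same notation. Then $\wU(\cdot,\cdot,\lambda)$ is a field for each $\lambda$ in the ball $J=\{|\lambda|\le\eta_0\}$. Identity \eqref{eq:A} and the bound in Proposition \ref{pr:reduction}(iv) remain true.

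Fix a small $\delta>0$ such that $\|\bar m_t-\bar m_0\|_{-r}\le\eta_0/4$ and $|A(t,\bar m_t,0)-I|\le1/4$ for $|t|\le\delta$. By \eqref{eq:unfold}, we may also require $\partial_\lambda\Psi(\delta,\bar m_\delta,0)$ to be invertible. Take $U$ from the first case of Lemma \ref{le:U}. For $\mu\in\cP$ near $\bar m_\delta$, the map $\Psi(\delta,\mu,\cdot)$ has a unique small zero $\lambda(\mu)$. Local uniqueness gives $\wU(\delta,\mu,\lambda(\mu))=U(\delta,\mu)$.

Given a small $\eta>0$, choose $\eta'\in(0,\eta)$ so that $|\lambda(\mu)|\le\eta$ whenever $\|\mu-\bar m_\delta\|_{-r}\le\eta'$. Define
\[
\Lambda=\lambda(m_\delta)\one_{\{\|m_\delta-\bar m_\delta\|_{-r}\le\eta'\}},\qquad
\cB=\Bigl\{\sup_{t_n\le t\le T}\|m_t-\bar m_t\|_{-r}>\eta'\Bigr\}.
\]
Outside $\cB$, the cutoff is inactive up to time $\delta$, the field $U$ is exact afterwards, and $|A(t,m_t,\lambda)-I|\le1/2$ for $t\le\delta$ and $|\lambda|\le\eta$. Until $\eta$ is fixed in Proposition \ref{pr:key}, the constants do not depend on it. Set
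\[
Y_t=\E_t\Lambda,\qquad\vartheta(t)=\E|\Lambda-Y_t|^2,\qquad\cV=\int_{t_n}^\delta\vartheta(t)\,dt,
\]
\[
\varepsilon=\frac1n+\PP(\cB),\qquad\cE=\varepsilon+\Bigl(\frac{\cV\log n}n\Bigr)^{1/2}.
\]
The function $\vartheta$ is nonincreasing and vanishes on $[\delta,T]$.

Divide $[t_n,\delta]$ into $O(\log n)$ intervals by the points $s_0=t_n$ and $s_i=(t_n+2^{i-1}/n)\wedge\delta$. For $i\ge1$ we have $(s_{i+1}-s_i)\vartheta(s_i)\le2\int_{s_{i-1}}^{s_i}\vartheta$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:dyadic}
\sum_i\Bigl(\frac{(s_{i+1}-s_i)(\vartheta(s_i)+\varepsilon)}n\Bigr)^{1/2}\le C\cE .
\end{equation}

We will substitute $\Lambda$, which is not adapted, for a parameter in stochastic integrals. The next lemma bounds the resulting bias.

\begin{lemma}\label{le:anticipate}
Let $N_t(\lambda)=\sum_j\int_{t_n}^th^j_s(\lambda)\cdot dB^j_s$ take values in a Hilbert space. Assume that the integrands are adapted and smooth in $\lambda\in J$, with $\sum_j\|\partial_\lambda^ih^j_s\|^2\le C_i/n$ for every $i$. Then, for $t_n\le a\le b\le\delta$,
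\begin{equation}\label{eq:sobolev}
\E\sup_{\lambda\in J}\|\partial_\lambda(N_b-N_a)(\lambda)\|^2\le C(b-a)/n ,
\end{equation}
and $\E\bigl\|\E_a[N_\delta(\Lambda)-N_a(\Lambda)]\bigr\|\le C\cE$.
\end{lemma}

\begin{proof}
The bound \eqref{eq:sobolev} follows from It\^o's isometry and Sobolev's embedding on $J$. Since $\E_a[(N_b-N_a)(Y_a)]=0$, it yields
\[
\E\bigl\|\E_a[(N_b-N_a)(\Lambda)]\bigr\|\le C\bigl((b-a)\vartheta(a)/n\bigr)^{1/2}.
\]
Apply this to each piece of $[a,\delta]$ cut out by the points $s_i$, and use \eqref{eq:dyadic}.
\end{proof}

Define $V_t(\lambda)=\wU(t,m_t,\lambda)$ for $t\le\delta$ and $V_t(\lambda)=U(t,m_t)$ for $t>\delta$. Let $R_t(\lambda)=u_t-V_t(\lambda)$. This process satisfies \eqref{eq:R} on both sides of $\delta$. Its jump at $\delta$ is $O(|\lambda-\Lambda|+\one_\cB)$, and $R_T=O(\one_\cB)$.

\begin{lemma}\label{le:slaving}
We have
\[
\E\int_{t_n}^Te_t\,dt\le C\cE,\qquad\E\int_{t_n}^T\|R_t(Y_t)\|_{r+1}\,dt\le C(\cV+\cE).
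\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Apply Lemma \ref{le:compare}(i) on $[\delta,T]$, and then on $[s,\delta]$ with $\lambda=Y_s$. This gives $\E\int_s^TQ\le C(\vartheta(s)+\varepsilon)$. Lemma \ref{le:price} therefore improves to
\[
\E\int_s^Te_t^2\,dt\le C(\vartheta(s)+\varepsilon)/n .
\]
Use the Cauchy--Schwarz inequality on each $[s_i,s_{i+1}]$ and on $[\delta,T]$. The first claim then follows from \eqref{eq:dyadic}.

\textbf{Step 2.} For fixed $\lambda$, write \eqref{eq:R} in mild form on $[t,T]$. Both sides are continuous in $\lambda$, so we may set $\lambda=\Lambda$ and then take $\E_t$. The terminal value and the jump at $\delta$ are $O(\one_\cB)$. The integrals involving $Z^j$ do not depend on $\lambda$, and neither does the integral of $D_\mu U[dM]$ after time $\delta$. Their conditional expectations vanish. The remaining stochastic integral, $\int_t^\delta e^{(s-t)\Delta}D_\mu\wU[dM_s]$, contributes at most $C\cE$ in $L^1$ by Lemma \ref{le:anticipate}.

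The functions $R_s(\cdot)$ and $\Gamma_s(\cdot)$ are $\cF_s$-measurable and have bounded second derivatives in $\lambda$. Taylor's formula at $Y_s$ gives
\[
\E_sR_s(\Lambda)=R_s(Y_s)+O(\E_s|\Lambda-Y_s|^2),\qquad\E_s\Gamma_s(\Lambda)=\Gamma_s(Y_s)+O(\E_s|\Lambda-Y_s|^2),
\]
in $\cH^{r+1}$ and $\cH^r$ respectively. By \eqref{eq:Gamma}, the function $f(t)=\E\|R_t(Y_t)\|_{r+1}$ thus satisfies
\[
f(t)\le C\vartheta(t)+C\cE+C\int_t^T(s-t)^{-1/2}\bigl(f(s)+\vartheta(s)+\E e_s\bigr)ds .
\]
Multiply by $e^{Kt}$ and integrate in $t$. For $K$ large, the term containing $f$ on the right is absorbed by the left-hand side. The second claim now follows from the first.
\end{proof}

\subsection{The reduced equation}
For $t\in[t_n,\delta]$, put
\[
\Psi_n(\lambda)=\Psi(t_n,m_{t_n},\lambda),\qquad A_t=A(t,m_t,Y_t),\qquad N_t(\lambda)=\int_{t_n}^tD_\mu\Psi(s,m_s,\lambda)[dM_s].
\]
The bracket of $N(0)$ has density $\Sigma(t,m_t,0)/n$.

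\begin{proposition}\label{pr:key}
For every sufficiently small $\eta$, there is a constant $C$ with the following properties.
\begin{enumerate}[(i)]
\item If $\lambda_0$ is $\cF_{t_n}$-measurable and $|\lambda_0|\le\eta$, then
\[
\E\bigl[(\Lambda-\lambda_0)\cdot\Psi_n(\Lambda)\bigr]+\tfrac18\cV\le C\,\frac{\log n}n .
\]
\item For $t\in[t_n,\delta]$,
\[
\E\Bigl|\E_t\Bigl[\Psi_n(\Lambda)+\int_{t_n}^tA_s(\Lambda-Y_s)\,ds+N_t(\Lambda)\Bigr]\Bigr|\le C\Bigl(\cV+\frac{\log n}n\Bigr).
\]
\item $\displaystyle\E\sup_{0\le t\le T}\|m_t-\bar m_t-\Lambda\cdot\rho_t\|_{-r}\le C\bigl(\E|\Lambda|^2+\cV^{1/2}+n^{-1/2}+\E\iota_n\bigr)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} For fixed $\lambda$, It\^o's formula and \eqref{eq:transport} give
\[
d\Psi(t,m_t,\lambda)=D_\mu\Psi\bigl[\sF(m_t,u_t)-\sF(m_t,V_t(\lambda))\bigr]dt+O(1/n+e_t+\one_\cB)\,dt+dN_t(\lambda).
\]
Insert $V_t(Y_t)$ between $u_t$ and $V_t(\lambda)$. By \eqref{eq:A}, the first drift term equals
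\[
A_t(\lambda-Y_t)+O\bigl(|\lambda-Y_t|^2+\|R_t(Y_t)\|_{r+1}\bigr).
\]
Integrate up to $\delta$ and set $\lambda=\Lambda$. Since $\Psi(\delta,m_\delta,\Lambda)=O(\one_\cB)$, Lemma \ref{le:slaving} yields
\begin{equation}\label{eq:reduced}
\Psi_n(\Lambda)+\int_{t_n}^\delta A_s(\Lambda-Y_s)\,ds+N_\delta(\Lambda)=\mathsf E,\qquad\E|\mathsf E|\le C(\cV+\cE).
\end{equation}

\textbf{Step 2.} Take the scalar product of \eqref{eq:reduced} with $\Lambda-\lambda_0$, whose norm is at most $2\eta$. Because $A_s$ and $Y_s-\lambda_0$ are $\cF_s$-measurable,
\[
\E\bigl[(\Lambda-\lambda_0)\cdot A_s(\Lambda-Y_s)\bigr]=\E\bigl[(\Lambda-Y_s)\cdot A_s(\Lambda-Y_s)\bigr]\ge\tfrac12\vartheta(s)-C\PP(\cB).
\]
Apply Lemma \ref{le:anticipate} to $(\lambda-\lambda_0)\cdot N(\lambda)$. We obtain
\[
\E\bigl[(\Lambda-\lambda_0)\cdot\Psi_n(\Lambda)\bigr]+\tfrac12\cV\le C\eta\cV+C\cE .
\]
Now fix $\eta$ with $C\eta\le1/4$. Assumption \ref{as:C} gives $\varepsilon\le C/n$, and so $C\cE\le\cV/8+C'\log n/n$. This proves (i).

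For (ii), take $\E_t$ in \eqref{eq:reduced}. The integral over $[t,\delta]$ drops out, and Lemma \ref{le:anticipate} controls $N_\delta(\Lambda)-N_t(\Lambda)$.

\textbf{Step 3.} Let $m'=m^{0,\bar m_0,\Lambda}$, so that $m'=\bar m+\Lambda\cdot\rho+O(|\Lambda|^2)$. On $[0,t_n\vee0]$, both $m$ and $m'$ are within $C(\iota_n+\cN)$ of $\bar m_0$. On $[t_n\vee0,\delta]$, apply Lemma \ref{le:compare}(ii) with $V=\wU(\cdot,\cdot,\Lambda)$, and use
\[
\|R_t(\Lambda)\|_{r+1}\le\|R_t(Y_t)\|_{r+1}+C|\Lambda-Y_t| .
\]
On $[\delta,T]$ and outside $\cB$, the path $m''=m^{\delta,m_\delta,\Lambda}$ is an equilibrium. For small $\eta$ it stays in the region where $U$ is exact. So Lemma \ref{le:compare}(ii), with $V=U$, compares $m$ with $m''$. By Proposition \ref{pr:reduction}(i)--(ii), $m''$ is within $C\|m_\delta-m'_\delta\|_{-r}$ of $m'$. Altogether,
\[
\sup_{[0,T]}\|m-m'\|_{-r}\le C\Bigl(\iota_n+\cN+\one_\cB+\int_{t_n}^T\bigl(\|R_t(Y_t)\|_{r+1}+|\Lambda-Y_t|\bigr)dt\Bigr).
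\]
Take expectations and use Lemma \ref{le:slaving} to obtain (iii).
\end{proof}

\section{Proofs of the limit theorems}\label{se:proofs}

\subsection{Identification of the Gibbs law}
The following lemma is independent of the game. It states that an approximate solution of \eqref{eq:intro2} has approximately the Gibbs law. We write $\cW_1$ for the Wasserstein distance on $\R^k$.

\begin{lemma}\label{le:localization}
Let $\Phi$ be a polynomial on $\R^k$ of degree $q+1\ge4$, with coefficients bounded by $C_*\ge1$ and with $D^2\Phi(\xi)\ge(|\xi|^{q-1}/C_*-C_*)I$. Let $\pi$ be the probability measure proportional to $e^{-\Phi(\xi)}d\xi$.

On a filtered probability space, let $\Xi$ be a random vector and let $Y_s=\E_s\Xi$. Let $N$ be a continuous martingale with $N_0=0$ and $d\langle N\rangle_s=\Sigma_sds$. Put $O_s=\int_0^sY-N_s$. Suppose that, for some $K\ge1$, $\epsilon>0$ and $S$,
\[
\E|\Xi|^{q+1}\le K,\qquad\E|\Xi-Y_S|^2\le K/S,\qquad\sup_{s\le S}\E|\Sigma_s-I|\le\epsilon,
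\]
\[
\E\bigl|\E_S\nabla\Phi(\Xi)+SY_S-O_S\bigr|\le\epsilon .
\]
There are constants $S_0$ and $C$, depending only on $(k,q,C_*)$, such that for $S\ge S_0$,
\[
\cW_1(\mathrm{Law}(\Xi),\pi)\le C\bigl(KS^{-1/(q-1)}+S\epsilon\bigr).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\pi_{s,o}$ be the probability measure proportional to $e^{o\cdot\xi-s|\xi|^2/2}\pi(d\xi)$, and let $y(s,o)$ be its mean.

For $s>C_*$, the potential of $\pi_{s,o}$ has Hessian at least $(s-C_*)I$. The Brascamp--Lieb inequality \cite{BL} then bounds the covariance by $(s-C_*)^{-1}I$, and Gaussian concentration bounds the higher central moments. For smaller $s$, note that $\Phi$ is the sum of a uniformly convex function and a bounded one. In both cases,
\begin{equation}\label{eq:moments}
\int|\xi-y(s,o)|^j\,\pi_{s,o}(d\xi)\le C_j(1+s)^{-j/2}.
\end{equation}

Let $\varphi$ be $1$-Lipschitz, and put $f(s,o)=\int\varphi\,d\pi_{s,o}$. This is a ratio of two solutions of the backward heat equation, so that
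\[
\partial_sf+\tfrac12\Delta f+y\cdot Df=0 .
\]
The derivatives of $f$ in $o$ are joint cumulants of $\varphi$ and $\xi$. Hence \eqref{eq:moments} gives $|Df|\le C(1+s)^{-1}$ and $|D^2f|\le C(1+s)^{-3/2}$. With $W_s=Y_s-y(s,O_s)$, It\^o's formula reads
\begin{equation}\label{eq:itof}
df(s,O_s)=\Bigl(Df\cdot W_s+\tfrac12\operatorname{Tr}\bigl[(\Sigma_s-I)D^2f\bigr]\Bigr)ds-Df\cdot dN_s .
\end{equation}

\textbf{Step 2.} We estimate $W_S$. Write $y=y(S,O_S)$. An integration by parts gives $\int\nabla\Phi\,d\pi_{S,O_S}+Sy=O_S$. Therefore
\[
SW_S+\nabla\Phi(Y_S)-\nabla\Phi(y)=\bigl[\nabla\Phi(Y_S)-\E_S\nabla\Phi(\Xi)\bigr]+\Bigl[\int\nabla\Phi\,d\pi_{S,O_S}-\nabla\Phi(y)\Bigr]+\mathsf E,
\]
with $\E|\mathsf E|\le\epsilon$. By the lower bound on $D^2\Phi$, the left-hand side has norm at least $(S-C_*)|W_S|+|W_S|^q/C$. By \eqref{eq:moments}, the second bracket is at most
\[
CS^{-1}(1+|y|^{q-2})\le CS^{-1}(1+|Y_S|^q+|W_S|^q).
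\]
For large $S$, the last term is absorbed on the left. For the first bracket, put $\theta=2/(q-1)\le1$. H\"older's inequality bounds its $L^1$ norm by
\[
C\,\E\bigl[(1+|\Xi|+|Y_S|)^{q-\theta}|\Xi-Y_S|^\theta\bigr]\le CKS^{-\theta/2}.
\]
We conclude that $S\,\E|W_S|\le C(KS^{-1/(q-1)}+\epsilon)$.

\textbf{Step 3.} Apply \eqref{eq:itof} to the coordinates of $y$. The matrix $Dy$ is the covariance of $\pi_{s,o}$, so its operator norm is at most $h(s)=\min\{C,1/(s-C_*)_+\}$. Since $Y$ is a martingale,
\[
\E|W_s|\le\E|W_S|+C\epsilon+\int_s^Sh(s')\,\E|W_{s'}|\,ds' .
\]
Now $\exp\int_s^Sh\le CS/(1+s)$. Gronwall's lemma and Step 2 give
\[
\E|W_s|\le\frac C{1+s}\bigl(KS^{-1/(q-1)}+S\epsilon\bigr).
\]
Inserting this into \eqref{eq:itof}, we get
\[
\Bigl|\E f(S,O_S)-\int\varphi\,d\pi\Bigr|\le C\bigl(KS^{-1/(q-1)}+S\epsilon\bigr).
\]
Finally, $|f(S,O_S)-\varphi(\Xi)|\le CS^{-1/2}+|W_S|+|Y_S-\Xi|$. Take expectations, and then the supremum over $\varphi$.
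\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Write $\kappa=\kappa_n$ and $\tau=\kappa^{q-1}$. Then $\kappa^{q+1}=1/n$ and $\tau/n=\kappa^{2q}$.

\textbf{Step 1: a priori bounds.} By the definition of $P_n$,
\begin{equation}\label{eq:taylor}
\Psi_n(\lambda)=\kappa^qP_n(\lambda/\kappa)+O(|\lambda|^{q+1}).
\end{equation}
The coefficients of $P_n$ are bounded, and its leading part converges to $P_0$. By \ref{as:B}(3) and Euler's identity, $\lambda\cdot P_0(\lambda)>0$ for $\lambda\ne0$. Hence, for $\eta$ small and $|\lambda|\le\eta$,
\[
\lambda\cdot\Psi_n(\lambda)\ge|\lambda|^{q+1}/C-C/n .
\]
Proposition \ref{pr:key}(i), with $\lambda_0=0$, gives
\begin{equation}\label{eq:apriori}
\E|\Lambda|^{q+1}+\cV\le C\log n/n .
\end{equation}
By Proposition \ref{pr:key}(iii), $\kappa^{-1}(m-\bar m)-\kappa^{-1}\Lambda\cdot\rho$ tends to zero in $L^1$, uniformly on $[0,T]$. It remains to find the limit law of $\Xi_n=\Lambda/\kappa$.

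\textbf{Step 2: rescaling.} Let $1\le S\le\tau^{-1/2}$ and $t_*=t_n+\tau S$. For $s\in[0,S]$, define
\[
\widehat Y_s=\kappa^{-1}Y_{t_n+\tau s},\qquad\widehat N_s=\kappa^{-q}N_{t_n+\tau s}(0),\qquad O_s=\int_0^s\widehat Y-\widehat N_s .
\]
We check the hypotheses of Lemma \ref{le:localization} for $\Xi_n$ and $\Phi_n$, in the filtration $(\cF_{t_n+\tau s})_s$. The condition on $D^2\Phi_n$ holds uniformly for large $n$, because the leading part of $\nabla\Phi_n$ converges to $P_0$. By \eqref{eq:apriori} and the inequality $\tau S\,\vartheta(t_*)\le\cV$, the two moment conditions hold with $K=C\log n$.

The bracket of $\widehat N$ has density $\Sigma(t,m_t,0)$ at time $t=t_n+\tau s$. For $t\le t_*$, we have $|t|+\|m_t-\bar m_0\|_{-r}\le C(\iota_n+\tau^{1/2}+\cN)$ and $\E|Y_t|\le\kappa K$. The matrices $A$ and $\Sigma$ are bounded, so Proposition \ref{pr:reduction}(iv) gives
\[
\E|A_t-I|^2+\E|\Sigma(t,m_t,0)-I|\le Cn^{-\beta_1}
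\]
for some $\beta_1>0$ that does not depend on $S$.

Now divide Proposition \ref{pr:key}(ii), at time $t_*$, by $\kappa^q$. By \eqref{eq:apriori}, its right-hand side becomes at most $C\kappa K$. On the left we make three replacements.
\begin{itemize}
\item Replacing $\kappa^{-q}\Psi_n(\Lambda)$ by $\nabla\Phi_n(\Xi_n)$ costs at most $C(\kappa+n^{-\beta})K$, by \eqref{eq:taylor}.
\item Replacing $A_t$ by $I$ costs at most $CSKn^{-\beta_1/2}$.
\item Replacing $N_{t_*}(\Lambda)$ by $N_{t_*}(0)$ costs at most $C\kappa KS^{1/2}$, by \eqref{eq:sobolev}.
\end{itemize}
What remains is $\E|\E_{t_*}\nabla\Phi_n(\Xi_n)+S\widehat Y_S-O_S|$. So all hypotheses of the lemma hold with $\epsilon=CSn^{-\beta_2}$, where $\beta_2>0$ does not depend on $S$.

\textbf{Step 3: conclusion.} Take $S=\min(n^{\beta_2/3},\tau^{-1/2})$, and let $\pi_n$ be the probability measure proportional to $e^{-\Phi_n}$. Lemma \ref{le:localization} gives, for some $\beta_3>0$,
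\begin{equation}\label{eq:rate}
\cW_1\bigl(\mathrm{Law}(\Xi_n),\pi_n\bigr)\le Cn^{-\beta_3}.
\end{equation}
By dominated convergence, $\pi_n$ converges to the probability measure proportional to $e^{-\Phi}$. \qed

\subsection{Proof of Theorem \ref{th:iid}}
Here $\iota_n=\|m_0-\bar m_0\|_{-r}$ is bounded, and $\E\iota_n^j\le C_jn^{-j/2}$. Let $G_n=-\langle m_0-\bar m_0,\zeta_0\rangle$. The classical central limit theorem gives $\sqrt n\,G_n\Rightarrow G$. By Taylor's formula,
\[
\Psi_n(\lambda)=P_0(\lambda)-G_n+O\bigl(|\lambda|^{q+1}+|\lambda|\iota_n+\iota_n^2\bigr).
\]
Let $\lambda_0=P_0^{-1}(G_n)$ if this vector has norm at most $\eta$, and let $\lambda_0=0$ otherwise. The second case has probability $O(1/n)$. In both cases $|\lambda_0|\le C\iota_n^{1/q}$.

Put $x=|\Lambda-\lambda_0|\le2\eta$. By \ref{as:B}(3), we have $(\Lambda-\lambda_0)\cdot(P_0(\Lambda)-P_0(\lambda_0))\ge x^{q+1}/C$. So, in the first case and for $\eta$ small, Young's inequality gives
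\[
(\Lambda-\lambda_0)\cdot\Psi_n(\Lambda)\ge\frac{x^{q+1}}C-Cx\bigl(x^{q+1}+x\iota_n+\iota_n^{1+1/q}\bigr)\ge\frac{x^{q+1}}{2C}-C'\iota_n^{(1+1/q)^2}.
\]
Proposition \ref{pr:key}(i) now yields
\[
\E x^{q+1}+\cV\le C\Bigl(\frac{\log n}n+n^{-(1+1/q)^2/2}\Bigr)=o\bigl(n^{-(q+1)/(2q)}\bigr).
\]
Thus $n^{1/(2q)}(\Lambda-\lambda_0)\to0$ in probability. By homogeneity, $n^{1/(2q)}\lambda_0\Rightarrow P_0^{-1}(G)$. The right-hand side of Proposition \ref{pr:key}(iii) is $o(n^{-1/(2q)})$, which completes the proof. \qed

\section{Two examples on the circle}\label{se:example}

\subsection{The models}
Let $d=1$. Let $H=H(p)$ be smooth and convex, with $H'$ and $H''$ bounded and with $H(p)=p^2/2$ for $|p|\le1$. Put $a(t)=(1-e^{-2t})/2$ and $a=a(T)$. For a small $h>0$, set
\[
g(x,m)=-2\chi(x)\cdot\mathsf s(\langle m,\varphi\rangle),\qquad\mathsf s(y)=\frac y{a\sqrt{1+|y|^2/h^2}} .
\]
We consider two choices of $\chi,\varphi:\T\to\R^k$.
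\begin{enumerate}[(a)]
\item $k=1$, $\chi=\sin x$ and $\varphi=\sin x+\gamma\sin3x$. This game is not potential when $\gamma\ne0$.
\item $k=2$ and $\chi=\varphi=(\cos x,\sin x)$. This is a synchronization game in the spirit of \cite{CCS}. In the formulas below, take $\gamma=0$.
\end{enumerate}
Assumption \ref{as:A} holds, with $M_0=L\le2h/a\le1$. Let $\bar m_t$ be the uniform law for all $t$, and let $\bar u=0$.

\subsection{Verification of the assumptions}
For $|b|\le1/2$, the value function with terminal cost $-2b\cdot\chi$ is $-2\log e^{(T-t)\Delta}e^{b\cdot\chi}$. If the population starts from $(t,\mu)$ and uses the associated feedback, then $\langle m_T,\varphi\rangle$ equals
\[
\Theta(t,\mu,b)=\int\frac{e^{(T-t)\Delta}(\varphi\,e^{b\cdot\chi})}{e^{(T-t)\Delta}e^{b\cdot\chi}}\,d\mu .
\]
Equilibria thus correspond to the fixed points of $y\mapsto\Theta(t,\mu,\mathsf s(y))$. The kernel corresponds to the null space of $I-D_b\Theta\,D\mathsf s$.

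The shift by $\pi$ shows that $\Theta(t,\bar m_0,\cdot)$ is odd. A direct computation gives $D_b\Theta(t,\bar m_0,0)=a(T-t)I$. If $(t,\mu)\in\cR$, a synchronous coupling shows that $\mu$ is within Wasserstein distance $M_0t$ of $\bar m_0$. Hence, in operator norm and for small $h$,
\[
|D_b\Theta(t,\mu,b)|\le a(T-t)+C|b|^2+CM_0t\le a+C|b|^2-\tfrac12e^{-2T}t .
\]
At $b=\mathsf s(y)$ we also have $|D\mathsf s(y)|\le a^{-1}(1-a^2|b|^2/h^2)^{1/2}$. For small $h$, the product of the two norms is therefore less than $1$, except when $t=0$ and $y=0$. There, $D_b\Theta\,D\mathsf s=I$. So Assumption \ref{as:C'} holds, and the kernel at time zero has dimension $k$.

Take $\omega=0$, $\omega_*=-2\chi$ and $\ell(m)=\langle m_T,\varphi\rangle$. This triple is admissible, because $D_b\Theta$ is invertible. Before normalization,
\[
\Psi(t,\mu,\lambda)=\Theta(t,\mu,\cdot)^{-1}(\lambda)-\mathsf s(\lambda).
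\]
At the base point, $\zeta_0=-a^{-1}e^{T\Delta}\varphi$ and $\partial_\lambda\wU=-2a^{-1}e^{-T}\chi$. It follows that
\[
A_0=a^{-2}e^{-2T}I,\qquad\Sigma_0=\varsigma A_0,\qquad\varsigma=1+9\gamma^2e^{-16T}.
\]
The normalization divides $\Psi$ by $\varsigma$. Before normalization, oddness in case (a) and $O(2)$-equivariance in case (b) give
\[
\Psi(t,\bar m_0,\lambda)=\Bigl(\frac1{a(T-t)}-\frac1a\Bigr)\lambda+c(t)|\lambda|^2\lambda+O(|\lambda|^5),
\]
where $c(t)$ is smooth and $c:=c(0)=1/(2ah^2)+O(1)$ as $h\to0$. So Assumption \ref{as:B} holds with $q=3$ for small $h$.

\subsection{The limit laws}
Let the players start at equally spaced points at time $t_n=\theta/\sqrt n$, with $\theta\in\R$. Then $\|m^n_{t_n}-\bar m_0\|_{-r}=O(n^{-r})$, and Theorems \ref{th:LLN} and \ref{th:main} give
\[
n^{-3/4}\sum_{i=1}^n\varphi(X^i_T)\ \Longrightarrow\ \Xi,\qquad
\PP(\Xi\in d\xi)\propto\exp\Bigl(-\frac1\varsigma\Bigl[\frac c4|\xi|^4+\frac{\theta e^{-2T}}{2a^2}|\xi|^2\Bigr]\Bigr)d\xi .
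\]
For $\theta<0$, this density has two modes in case (a) and a circle of modes in case (b). The factor $\varsigma$ acts as a temperature. It exceeds $1$ exactly when the game is not potential.

If the players start from independent uniform positions at time $0$, Theorem \ref{th:iid} gives instead
\[
n^{-5/6}\sum_{i=1}^n\varphi(X^i_T)\ \Longrightarrow\ c^{-1/3}|G|^{-2/3}G,
\]
where $G$ is centered Gaussian with covariance $(e^{-2T}+\gamma^2e^{-18T})(2a^2)^{-1}I$.

\appendix
\section{The deterministic reduction}\label{ap:reduction}

\subsection*{Proof of Proposition \ref{pr:reduction}}
\textbf{Step 1: a fixed point equation.} Extend a path started at time $t$ by a constant on $[-1,t]$, and work in $C([-1,T];\cH^{-r}\times\cH^{r+1})$. With $s'=s\vee t$, define $(\mathsf S_t\mu)_s=(e^{(s'-t)\Delta}\mu,0)$. Define $\cK_t(m,u)$ at time $s$ to be the pair
\[
\Bigl(\int_t^{s'}e^{(s'-\sigma)\Delta}\sF(m_\sigma,u_\sigma)\,d\sigma,\ \ e^{(T-s')\Delta}g(\cdot,m_T)-\int_{s'}^Te^{(\sigma-s')\Delta}\sH(m_\sigma,u_\sigma)\,d\sigma\Bigr).
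\]
System \eqref{eq:mfg} then reads $X=\mathsf S_t\mu+\cK_t(X)$ for $X=(m,u)$.

The space $\cH^r$ is an algebra and acts on $\cH^{-r}$ by multiplication. So $\sF$ and $\sH$ are smooth from $\cH^{-r}\times\cH^{r+1}$ into $\cH^{-r-1}$ and $\cH^r$ respectively. The Duhamel integrals recover the lost derivative. They also gain $1/4$ of a further derivative and are $1/4$-H\"older in time. The term involving $g$ is smooth in $x$. Consequently $\cK_t$ is smooth, and it is $1/4$-H\"older in $t$ together with its derivatives, uniformly on bounded sets. By the Arzel\`a--Ascoli theorem, $D\cK_t$ is compact. Thus $I-D\cK_t$ is a Fredholm operator of index zero.

\textbf{Step 2: admissible triples.} Linearize at $(\bar m,\bar u)$ on $[0,T]$. If $(\rho,z)$ belongs to the kernel and $\rho=0$, then $z=0$, by uniqueness for the backward equation. Hence there is an $\ell$ that is injective on the kernel.

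A source $(\omega,\omega_*)$ adds to the fixed point equation the element $(0,z)$, where $z$ solves the backward heat equation with these data. Every smooth $z$ arises in this way, and cutting off $\omega$ near time $0$ changes $z$ only slightly. The elements produced by allowed sources are therefore dense in $\{0\}\times C([0,T];\cH^{r+1})$. This subspace and the range of $I-D\cK_0$ together span the whole space, because the linearized forward equation with $z=0$ is solvable for every right-hand side. The range is closed and has codimension $k$. So we can find $k$ allowed sources that span a complement of it. With these choices, the triple is admissible.

\textbf{Step 3: the implicit function theorem.} For any admissible triple, the linearization of \eqref{eq:bordered} is injective and has index zero, so it is invertible. The implicit function theorem gives the solution as a function of $(t,\mathsf S_t\mu,\lambda)$. This function is smooth in the last two arguments, and it is $1/4$-H\"older in the first, together with its derivatives. The operators $\mathsf S_t$ are bounded and strongly continuous in $t$, and they are $1/2$-H\"older in $t$ on $\cH^{-r+1}$. Part (i) follows.

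Admissibility makes $\ell$ a bijection from the kernel to $\R^k$. The $\lambda$-derivatives of the solution are therefore kernel elements, with $\partial_\lambda\psi=0$. This is (iii).

For (iv), note that $D_x\zeta(x)=-D_\mu\Psi[D\delta_x]$ and that $D\delta_x$ is bounded in $\cH^{-r+1}$. So the integrands that define $A$ and $\Sigma$ are $1/4$-H\"older in $(t,\mu,\lambda)$, uniformly in $x$. They are also bounded in $\cH^{r-1}$. On $\cP$, interpolation gives $\|\mu-\bar m_0\|_{-r+1}\le C\|\mu-\bar m_0\|_{-r}^{1/2}$. This proves (iv).

\textbf{Step 4: the equations.} Decrease $\eta_0$ so that $\omega$ vanishes up to time $\eta_0$ and $\ell$ involves only later times. The restriction of a solution to $[s,T]$ then solves \eqref{eq:bordered} from $(s,m_s)$, with the same $\lambda$ and $\psi$. Local uniqueness gives the first claim in (ii). In particular,
\[
\wU(s,m_s,\lambda)=u_s,\qquad\Psi(s,m_s,\lambda)=\psi .
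\]
If $\mu\in\cP$, then $m$ stays in $\cP$ and is $C^1$ in $\cH^{-r}$, while $u$ is $C^1$ in $\cH^{r-1}$. By (i), as $s\downarrow t$,
\[
\wU(s,\mu,\lambda)-\wU(t,\mu,\lambda)=u_s-u_t-D_\mu\wU(t,\mu,\lambda)[m_s-\mu]+o(s-t).
\]
Thus $\wU$ has a right derivative in time, given by \eqref{eq:master}. This derivative is continuous, so $\wU$ is $C^1$ in time. The same argument gives \eqref{eq:transport}. \qed

\subsection*{Proof of Lemma \ref{le:U}}
At each point of $\mathcal S$, the operator $I-D\cK_t$ is invertible. Steps 3 and 4 above, without $\lambda$ and $\psi$, give a local branch of equilibria and a local solution of \eqref{eq:master}.

These local solutions agree on a neighborhood of $\mathcal S$ in $[\delta,T]\times\cP$. In the first case this follows from local uniqueness, with radii that are uniform along the compact curve $\mathcal S$. In the second case, compactness shows that every equilibrium from a nearby point is close to the unique equilibrium from the given point of $\mathcal S$. It therefore lies on the local branch.

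Glue finitely many local solutions with smooth cutoffs whose sum equals $1$ near $\mathcal S$. The terms involving derivatives of the cutoffs cancel where the sum is $1$. Elsewhere the remainder is bounded in $\cH^r$, because the cutoffs do not depend on $x$ and thus commute with $\Delta$. \qed

\begin{thebibliography}{99}
\bibitem{AP} J. M. G. Amaro de Matos and J. F. Perez, \emph{Fluctuations in the Curie--Weiss version of the random field Ising model}, J. Stat. Phys. \textbf{62} (1991).
\bibitem{AL} M. Arnese and D. Lacker, \emph{Sharp propagation of chaos for mean field Langevin dynamics, control, and games}, arXiv:2603.10988.
\bibitem{BC} E. Bayraktar and A. Cohen, \emph{Analysis of a finite state many player game using its master equation}, SIAM J. Control Optim. \textbf{56} (2018).
\bibitem{BAB} G. Ben Arous and M. Brunaud, \emph{M\'ethode de Laplace: \'etude variationnelle des fluctuations de diffusions de type ``champ moyen''}, Stochastics Stochastics Rep. \textbf{31} (1990).
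\bibitem{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976).
\bibitem{BrC} A. Briani and P. Cardaliaguet, \emph{Stable solutions in potential mean field game systems}, NoDEA \textbf{25} (2018).
\bibitem{CDLL} P. Cardaliaguet, F. Delarue, J.-M. Lasry and P.-L. Lions, \emph{The master equation and the convergence problem in mean field games}, Ann. of Math. Stud. 201, Princeton University Press, 2019.
\bibitem{CCS} R. Carmona, Q. Cormier and H. M. Soner, \emph{Synchronization in a Kuramoto mean field game}, Comm. Partial Differential Equations \textbf{48} (2023).
\bibitem{CD2} R. Carmona and F. Delarue, \emph{Probabilistic theory of mean field games with applications II}, Springer, 2018.
\bibitem{CDFP} A. Cecchin, P. Dai Pra, M. Fischer and G. Pelino, \emph{On the convergence problem in mean field games: a two state model without uniqueness}, SIAM J. Control Optim. \textbf{57} (2019).
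\bibitem{CDi} A. Cecchin and J. Dianetti, \emph{Convergence for linear quadratic potential mean field games}, arXiv:2602.14842.
\bibitem{CP} A. Cecchin and G. Pelino, \emph{Convergence, fluctuations and large deviations for finite state mean field games via the master equation}, Stochastic Process. Appl. \textbf{129} (2019).
\bibitem{DJS} S. Daudin, J. Jackson and B. Seeger, \emph{A selection principle for submodular potential mean field games}, arXiv:2612.15559.
\bibitem{Dawson} D. A. Dawson, \emph{Critical dynamics and fluctuations for a mean-field model of cooperative behavior}, J. Stat. Phys. \textbf{31} (1983).
\bibitem{DFT} F. Delarue and R. Foguen Tchuendom, \emph{Selection of equilibria in a linear quadratic mean-field game}, Stochastic Process. Appl. \textbf{130} (2020).
\bibitem{DLR} F. Delarue, D. Lacker and K. Ramanan, \emph{From the master equation to mean field game limit theory: a central limit theorem}, Electron. J. Probab. \textbf{24} (2019).
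\bibitem{EM} A. El Alaoui and A. Montanari, \emph{An information-theoretic view of stochastic localization}, IEEE Trans. Inform. Theory \textbf{68} (2022).
\bibitem{Eldan} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013).
\bibitem{EN} R. S. Ellis and C. M. Newman, \emph{Limit theorems for sums of dependent random variables occurring in statistical mechanics}, Z. Wahrsch. Verw. Gebiete \textbf{44} (1978).
\bibitem{HKK} K. Hiura, H. Koike and K. Kanazawa, \emph{Detailed balance and phase transition in Nash equilibria of mean-field Ising game}, arXiv:2610.36518.
\bibitem{Ilin} A. M. Il'in, \emph{Matching of asymptotic expansions of solutions of boundary value problems}, Transl. Math. Monogr. 102, American Mathematical Society, 1992.
\bibitem{Lacker} D. Lacker, \emph{On the convergence of closed-loop Nash equilibria to the mean field game limit}, Ann. Appl. Probab. \textbf{30} (2020).
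\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and quasi-linear equations of parabolic type}, American Mathematical Society, 1968.
\end{thebibliography}

\end{document}
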